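\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\tr{\mathrm{tr}}
\def\D{\mathcal{D}}
\def\B{\mathcal{B}}
\def\Q{\mathcal{Q}}
\def\P{\mathcal{P}}
\def\e{\varepsilon}
\def\p{\partial}

\begin{document}
\title{Gradient estimates for Ricci flows collapsing along Ricci-flat fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shi's estimates need a bound on the curvature tensor, and there is no such bound when a manifold collapses along non-flat Ricci-flat fibres. We prove local estimates which are uniform in this kind of collapse. If a Ricci flow is $C^0$-close to the product of a ball and an arbitrarily small manifold with a parallel spinor, then its Ricci curvature and all its horizontal derivatives are bounded. Estimates of this kind were known for K\"ahler--Ricci flows. We deduce a uniform existence time for such collapsed metrics, identify the limit as a harmonic Ricci flow, and show that a bound on $\Ric$ along the Ricci flow does not bound $\nabla\Ric$.
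\end{abstract}

\section{Introduction}

The Ricci flow of R. S. Hamilton \cite{Ham} is used both to smooth a metric and to find a canonical one. Both uses rest on the estimates of W. X. Shi \cite{Shi}: a bound $|\Rm|\le K$ persists for a time of order $1/K$ and controls every derivative of the curvature. X. Chen, L. J. Cheng and J. Mao \cite{CCM} derived the local form of these estimates, and its analogues for other flows, from a martingale argument.

These estimates say little about one basic way in which metrics of bounded Ricci curvature degenerate. Suppose that a manifold is fibred by Ricci-flat manifolds of small diameter $\e$, for instance K3 surfaces, Calabi--Yau manifolds or $G_2$-manifolds. The curvature is then of order $\e^{-2}$, also on every cover. Shi's theory reaches only times of order $\e^2$, whereas the base and the shape of the fibres should evolve in times of order one.

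We recall what is known without a curvature bound. X. Dai, G. Wei and R. Ye \cite{DWY} obtained a uniform existence time from bounds on the Ricci curvature and the conjugate radius. C.-W. Chen \cite{Chen} asked whether $|\Ric|$ controls $|\nabla\Ric|$ along the flow, and proved this under an injectivity radius bound. Neither hypothesis holds for the fibrations above. Collapse along flat or nilpotent fibres was studied by J. Lott \cite{Lott}. For curved fibres, the uniform estimates that we know of are in K\"ahler geometry. H.-J. Hein and V. Tosatti \cite{HT1,HT2} proved higher order estimates for collapsing Calabi--Yau metrics. H.-J. Hein, M.-C. Lee and V. Tosatti \cite{HLT}, starting from the $C^0$ estimate of \cite{TWY}, proved the conjectures of Song and Tian on smooth convergence and bounded Ricci curvature for collapsing immortal K\"ahler--Ricci flows. These proofs work with a complex Monge--Amp\`ere equation, which has no counterpart for a general Ricci flow or for a metric of holonomy $G_2$.

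In this paper we show that no complex structure is needed. Let $(X,\gamma_0)$ be a closed simply connected manifold with a parallel spinor. We prove that any Ricci flow on $B_1\times X\times(-1,0]$ which is $\delta$-close to $dx^2+\e^2\gamma_0$ in $C^0$ satisfies
$$|\Ric|\le C$$
in the interior. In suitable coordinates, all derivatives of the metric and of $\Ric$ along the base are bounded too. Here $\delta$ and $C$ do not depend on $\e$, and nothing is assumed about completeness, derivatives or gauge. It follows that metrics of bounded Ricci curvature with such fibres can be flowed for a time independent of $\e$, and that the limit is the harmonic Ricci flow of R. M\"uller \cite{Mu} into the moduli space of $X$. The bound $|\nabla\Ric|\le C/\e$ that we obtain is sharp, which answers Chen's question negatively in dimensions at least five. We do not treat singular fibres, and $C^0$-closeness is a hypothesis of the local estimate.

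The norm of a tensor is useless for a martingale argument here, since its equation has a potential of size $\e^{-2}$. Its $L^2$ norm over a fibre, however, gives a submartingale along Brownian motion on the base. We combine this with a Lyapunov--Schmidt reduction on each fibre and with the reflection $x\mapsto-x$, which removes all first order terms. Stability and integrability are used in the spirit of N. Sesum \cite{Ses}. The passage from $C^0$-closeness to smoothness goes back to M. Simon \cite{Sim} in the absence of fibres, and the splitting maps are modelled on those of \cite{CC}.

Section 2 describes the Ricci--DeTurck flow near $\R^k\times X$ and gives its normal form (Proposition \ref{normal}). In Section 3 we prove the derivative estimates in DeTurck gauge (Theorem \ref{core}) and construct this gauge from $C^0$-closeness (Theorem \ref{gauge}). Section 4 contains the main results: the local estimate (Theorem \ref{main}), the existence theorem (Theorem \ref{exist}), the limit equation (Theorem \ref{limit}) and the counterexample (Theorem \ref{sharp}).

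\section{Ricci--DeTurck flow associated with a Ricci-flat fibre}

Let $(X,\gamma_0)$ be a closed simply connected Ricci-flat manifold of positive dimension, and let $\Delta_L=\Delta+2\Rm$ act on symmetric $2$-tensors. There are no nonzero parallel vector fields on $X$, and the elements of $\ker\Delta_L$ are divergence-free with constant trace. We call $X$ \emph{admissible} if
\begin{itemize}
\item[(S)] $\int_X\langle\Delta_Lv,v\rangle\le0$ for every $v$;
\item[(I)] there is a smooth family of Ricci-flat metrics $\gamma_\nu=\gamma_0+\nu+O(|\nu|^2)$, defined for small $\nu\in\ker\Delta_L$.
\end{itemize}
Both conditions hold when $X$ has a nonzero parallel spinor, by \cite{DWW} and \cite{AKWW} respectively. This covers the holonomy groups $SU(m)$, $Sp(m)$, $G_2$, $Spin(7)$ and their products. From now on $X$ is admissible.

Fix $k\ge1$, $n=k+\dim X$, $p=2(n+2)$ and $\alpha=1/2$. Put $\bar g=dx^2+\gamma_0$ on $\R^k\times X$. For $q=(x,t)$ let
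$$Q_r(q)=B_r(x)\times(t-r^2,t],\qquad P_r(q)=Q_r(q)\times X.$$
We omit $q$ when $q=0$, and $d(q,q')$ is the parabolic distance. H\"older spaces on $P_r$ are parabolic; for the Schauder, $L^p$ and embedding theorems see \cite{Lie}. Unless stated otherwise, constants depend only on $X$ and $k$.

We consider $g=\bar g+u$ solving
\begin{equation}\label{dt}
\p_tg=-2\Ric(g)+\mathcal L_Wg+f,\qquad W^a=g^{bc}(\Gamma^a_{bc}-\bar\Gamma^a_{bc}).
\end{equation}
The forcing term $f$ is needed only in Sections 4.2 and 4.4. The equation has the form
\begin{equation}\label{dt2}
\P u:=(\p_t-\Delta_x-\mathcal A)u=\Q(u)+f,
\end{equation}
where $\Q$ is a smooth second order expression vanishing quadratically at $u=0$. The operator $\mathcal A$ acts along $X$: it is the scalar Laplacian on the base components of $u$, the rough Laplacian on the mixed components, and $\Delta_L$ on the fibre components. Thus $\mathcal A\le0$, with kernel $\mathcal K=S^2\R^k\oplus\ker\Delta_L$. Let $\Pi$ be the $L^2(X)$-projection onto $\mathcal K$, and write $\mu=\Pi u$. Then
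\begin{equation}\label{mu}
(\p_t-\Delta_x)\mu=\Pi\Q(u)+\Pi f .
\end{equation}

By the implicit function theorem we may pull back $\gamma_\nu$ by a diffeomorphism so that its DeTurck field vanishes. This does not change its first order term. Hence there is a smooth family of stationary solutions $u_\mu$, defined for small $\mu\in\mathcal K$, with $\Pi u_\mu=\mu$ and $W=0$, such that $\bar g+u_\mu$ is the product of a Euclidean metric and a Ricci-flat metric.

Let $\iota$ change the sign of the mixed components, and write $u=u^++u^-$ with $\iota u^\pm=\pm u^\pm$. The equation is invariant under the reflection $u(x)\mapsto\iota u(-x)$. Also $\Pi\iota=\Pi$ and $\iota u_\mu=u_\mu$.

We write $\p$ for derivatives in $x$, and $\D=(\p^2,\p_t)$. Let $Y^j$ be the space of $C^{j,\alpha}$ tensors along one fibre, and let $\B=C^{2,\alpha}(\overline{P_1})$, with norm $\|\cdot\|$. It is convenient to regard $u$ and $f$ as smooth $\B$-valued functions on the base:
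$$U(q)=u(q+\cdot)|_{P_1},\qquad F(q)=f(q+\cdot)|_{P_1}.$$

An \emph{even expression} is a smooth Banach space valued function $E$ of $(u,\p u,\p^2u)\in Y^2\times(Y^1)^k\times(Y^0)^{k^2}$, defined near $0$, which vanishes at every $(u_\mu,0,0)$ and is invariant under
$$(u,\p u,\p^2u)\mapsto(\iota u,-\iota\p u,\iota\p^2u).$$
Examples are $\Pi\Q(u)$, $\Pi\Ric(g)$, the scalar curvature $R$, the fibre component of $W$, and $u^+-u_{\Pi u}$. Along a solution, every even expression is of second order in the base derivatives.

\begin{proposition}\label{normal}
Let $E$ be an even expression. There are smooth functions $A$ and $B$ near $0\in\B\times\B$, with values in the bounded linear and bilinear maps respectively, such that every solution of \eqref{dt} with $U$ and $F$ small satisfies
\begin{equation}\label{nf}
E=A(U,F)[\D U,F]+B(U,F)[\p U,\p U].
\end{equation}
If $dE(0)=0$, as for $E=\Pi\Q(u)$, then $A(0,0)=0$.
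\end{proposition}

\begin{proof}
On a fixed fibre, regard $b=\p u\in(Y^1)^k$ and $s=(\p^2u,\p_tu-f)\in(Y^0)^{k^2+1}$ as parameters. The component of \eqref{dt2} orthogonal to $\mathcal K$ is an equation for $u-\mu$, whose linearization is the invertible operator $\mathcal A|_{\mathcal K^\perp}$. The implicit function theorem gives a smooth $Y^2$-valued map $K$ with
\begin{equation}\label{K}
u=K(\mu,b,s),\qquad K(\mu,0,0)=u_\mu,\qquad K(\mu,-\iota b,\iota s)=\iota K(\mu,b,s).
\end{equation}
The last two identities follow from uniqueness.

Hence $E=\Phi(\mu,b,s)$, where $\Phi(\mu,0,0)=0$ and $\Phi(\mu,b^+,0)$ is an even function of $b^+$. By Taylor's formula,
\begin{equation}\label{taylor}
E=B_0[b^+,b^+]+A_1[b^-]+A_2[s],
\end{equation}
with coefficients smooth in $(\mu,b,s)$. If $dE(0)=0$, then $A_1$ and $A_2$ vanish at the origin.

It remains to treat $b^-=\p u^-$. Differentiating $u^-=K^-(\mu,b,s)$ in $x$ gives
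$$b^-=d_\mu K^-[\Pi b]+d_bK^-[\p b]+d_sK^-[\p s].$$
Since $K^-(\mu,0,0)=0$, the first term is a sum of terms bilinear in $(b,b)$ or in $(b,s)$, with smooth coefficients. Insert this in \eqref{taylor}. Finally, $(\mu,b,s)$ is a bounded linear function of $(U,F)$, the variable $b$ is one of $\p U$, and $(s,\p b,\p s)$ is one of $(\D U,F)$. This gives \eqref{nf}.
\end{proof}

The next lemma says that a solution of the linear equation is controlled by its projection to $\mathcal K$. It is the place where (S) is used.

\begin{lemma}\label{lin}
There are $c,C>0$, and for each $R_0\ge4$ a constant $C'=C'(R_0)$, such that every smooth $v$ on $\overline{P_{R_0}}$ satisfies
$$\|v\|\le Ce^{-cR_0}\sup_{P_{R_0}}|v|+C'\|\Pi v\|_{L^p(Q_{R_0})}+C'\|\P v\|_{C^\alpha(P_{R_0})}.$$
\end{lemma}

\begin{proof}
Suppose first that $\P v=0$ and $\Pi v=0$. If $\lambda_1>0$ is the spectral gap of $\mathcal A$, then $\phi=\int_X|v|^2$ satisfies $(\p_t-\Delta_x)\phi\le-2\lambda_1\phi$. Let $\mathbf B$ be a Brownian motion in $\R^k$ and let $(x,t)\in Q_2$. By It\^o's formula,
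$$e^{-2\lambda_1s}\phi(x+\sqrt2\,\mathbf B_s,t-s)$$
is a submartingale up to the exit time $\tau$ from $Q_{R_0-1}$. Hence
$$\phi(x,t)\le\mathbb E[e^{-2\lambda_1\tau}]\sup\phi\le C_1e^{-2cR_0}\sup\phi.$$
Interior estimates give $\|v\|\le\frac12Ce^{-cR_0}\sup|v|$ for a suitable $C$.

Now fix $R_0$ and suppose that no $C'$ works. Then there are $v_i$ with $\|v_i\|=1$ and $Ce^{-cR_0}\sup|v_i|\le1$, for which the last two norms tend to zero. A subsequence converges locally uniformly to some $v$ with $\P v=0$ and $\Pi v=0$. The Schauder estimate for $v_i-v$ shows that it converges in $\B$. So $\|v\|=1$, while the first step gives $\|v\|\le\frac12$.
\end{proof}

\section{Derivative estimates}

We will repeatedly use the following absorption argument. Let $a\ge0$ be a function on $[\rho_1,\rho_2]$ and let $N\ge1$. Suppose that $a\le Mr^N$, and that
\begin{equation}\label{abs}
a(\rho)\le\tfrac12a(\rho')+M(\rho'-\rho)^{-N}\qquad\text{whenever }\rho'-\rho\ge C_0/r.
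\end{equation}
Then $a(\rho)\le C(N,C_0)M(\rho_2-\rho)^{-N}$. Indeed, let $S=\sup(\rho_2-\rho)^Na(\rho)$ and take $\rho'=\rho+(\rho_2-\rho)/4N$. Using \eqref{abs} if $\rho'-\rho\ge C_0/r$, and the crude bound $a\le Mr^N$ otherwise, we get $S\le\frac23S+CM$.

For a solution of \eqref{dt} such that $U$ is defined on $Q_r$, put
$$\lambda(r)=r\sup_{Q_r}\|\p U\|+r^2\Big(\fint_{Q_r}\|\D U\|^p\Big)^{1/p}.$$

\begin{theorem}\label{core}
There are $\eta_0>0$ and $r_0$ with the following property. Let $r\ge r_0$ and $\eta\le\eta_0$, and let $u$ be a smooth solution of \eqref{dt} with $\|U\|\le\eta$ and $r^2\|F\|\le\eta$ on $Q_r$.

{\rm(i)} We have $\lambda(r/2)\le C\eta$. Moreover, on $Q_{r/2}$,
\begin{equation}\label{lip}
\|U(q)-U(q')\|\le\frac{C\eta\,d(q,q')}r,\qquad\|u-u_\mu\|_{Y^2}+|\nabla_g^2x|\le\frac{C\eta}r,
\end{equation}
and $\fint_{P_{r/2}}|R|^p\le(C\eta r^{-2})^p$.

{\rm(ii)} If $f=0$ and $\lambda:=\lambda(r)\le1$, then for all $j,l\ge0$ we have on $P_{r/2}$
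$$r^{-1}|\bar\nabla^l\p^{j+1}u|+|\bar\nabla^l\p^j\p_tu|+|\bar\nabla^l\p^j\Ric(g)|\le C_{j,l}\,\lambda\,r^{-j-2}.$$
\end{theorem}

\begin{proof}
\emph{Step 1: the basic inequality.} Let $\beta$ be a multi-index in $x$ of length $j$, and assume $f=0$ if $j\ge1$. Put $V=\p^\beta\D U$. Differentiate \eqref{mu}, using Proposition \ref{normal} for $\Pi\Q$. Differentiate also \eqref{dt2}, regarding $\Q$ as a smooth map $\B\to C^\alpha(P_1)$ with $d\Q(0)=0$. This gives
\begin{equation}\label{master}
|(\p_t-\Delta_x)\p^\beta\mu|(q)+\|\P\p^\beta\D u\|_{C^\alpha(P_1(q))}\le C\eta\|V(q)\|+e_\beta(q),
\end{equation}
where $C$ does not depend on $\beta$, and $e_0=C(\|\p U\|^2+\|F\|)$. For $j\ge1$, the term $e_\beta$ is a sum of products of at least two factors, of total order $j+2$, where $\D$ has order two. Each factor is some $\|\p^iU\|$ with $1\le i\le j$, except for at most one factor $\|\p^i\D U\|$ with $i<j$.

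Apply Lemma \ref{lin} to $\p^\beta\D u$ at $q$, and cover $P_{R_0}$ by the cylinders $P_1(q')$, where $q'$ runs over a set $Z\subset Q_{R_0}$ of at most $CR_0^{k+2}$ points. Fix $R_0$ large and then $\eta_0$ small. We obtain
\begin{equation}\label{fast}
\|V(q)\|\le\frac1{4|Z|}\sum_{q'\in Z}\|V(q+q')\|+C\sum_{q'\in Z}e_\beta(q+q')+C\|\p^\beta\D\mu\|_{L^p(Q_{R_0}(q))}.
\end{equation}

For the rest of the proof we rescale the base variables so that $Q_r$ becomes $Q_1$, keeping the norm of $\B$ fixed. The inequalities above are homogeneous, with $F$ replaced by $r^2F$, and the shifts now have size at most $R_0/r$. Let $a(\rho)=\|V\|_{L^p(Q_\rho)}$. Take $L^p$ norms in \eqref{fast}, and estimate its last term by \eqref{master} and the interior $L^p$ estimate for the heat equation. For small $\eta_0$ and $\rho'-\rho\ge2R_0/r$ this yields
\begin{equation}\label{iter}
a(\rho)\le\tfrac13a(\rho')+C\|e_\beta\|_{L^p(Q_{\rho'})}+C(\rho'-\rho)^{-2}\sup_{Q_{\rho'}}|\p^\beta\mu|.
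\end{equation}

\emph{Step 2: proof of} (i). Take $\beta=0$. For $0<\ell\le\rho'-\rho$ and $q\in Q_\rho$, Taylor's formula gives
$$\|\p_iU\|\le2\eta/\ell+\ell M_i,$$
where $M_i$ is the maximal function of $1_{Q_{\rho'}}\|\p_i^2U\|$ in the direction $x_i$ (compare \cite{MS}). Optimizing in $\ell$ and using the maximal inequality, we get
$$\big\|\,\|\p U\|^2\big\|_{L^p(Q_\rho)}\le C\eta\,a(\rho')+C\eta^2(\rho'-\rho)^{-2}.$$
Together with \eqref{iter}, used with an intermediate radius, this gives \eqref{abs} with $M=C\eta$ and $N=2$. Schauder estimates at the scale of the fibre give the crude bound $a(7/8)\le C\eta r^2$. Hence $a(3/4)\le C\eta$.

The parabolic Sobolev embedding, applied to $U$ composed with unit linear functionals, now bounds $\p U$ and proves the first estimate in \eqref{lip}. In the original variables it follows that $b$ and $s$ in \eqref{K} are $O(\eta/r)$; for $\p_tu$, compare it with the difference quotient over unit time. So \eqref{K} gives the second estimate in \eqref{lip}, since $\nabla^2x=0$ for a product metric. The bound on $R$ follows from Proposition \ref{normal}.

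\emph{Step 3: proof of} (ii). We show by induction on $j$ that $\|\p^j\D U\|_{L^p}\le C_j\lambda$ on compact subsets of $Q_1$. The case $j=0$ is the hypothesis. If the claim holds below $j$, then the Sobolev embedding gives $\|\p^iU\|\le C\lambda$ for $1\le i\le j$. So $\|e_\beta\|_{L^p}\le C\lambda$ for $|\beta|=j$. Since $\p u$ solves a linear parabolic equation, Schauder estimates give the crude bound $a\le C_j\lambda r^{j+2}$. The claim follows from \eqref{iter} and absorption. In particular $\|\p^iU\|\le C_i\lambda$ for every $i\ge1$.

Next we bound $\p^j\p_tU$ pointwise, again by induction on $j$. As $\p^{j+2}\mu$ is bounded by $C\lambda$, inequality \eqref{master} gives
$$|\p^\beta\D\mu|\le C\eta\|V\|+C_j\lambda.$$
Insert this in \eqref{fast}, take suprema and absorb. The crude bound for $j=0$ comes from the linear equation satisfied by $\p_tu$.

Finally, $\Ric$ satisfies $\p_t\Ric=\Delta_{L,g}\Ric+\mathcal L_W\Ric$. This reads $\P\Ric=\mathcal R(U)\Ric$, where $\mathcal R(U):\B\to C^\alpha(P_1)$ depends smoothly on $U$ and $\mathcal R(0)=0$. Proposition \ref{normal} and the bounds just proved give $|\p^j\Pi\Ric|\le C_j\lambda r^{-j-2}$ in the original variables. By \eqref{K} we also have the crude bound $|\Ric|\le C\lambda/r$. So Lemma \ref{lin} and absorption, applied inductively to $\p^\beta\Ric$, give $\|\p^j\Ric\|\le C_j\lambda r^{-j-2}$. The estimates for all $l$ follow from Schauder estimates at the scale of the fibre for the differentiated equations.
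\end{proof}

We now construct the gauge. Denote the given coordinates on $P_L$ by $(\xi,\zeta,t)$, with $\xi\in\R^k$ and $\zeta\in X$. Let $g(t)$ be a smooth family of metrics on $P_L$, and put $f=\p_tg+2\Ric$ and $\Box=\p_t-\Delta_g$. We fix a sequence of constants $\Lambda_j$ and assume
\begin{equation}\label{H}
|g-\bar g|\le\delta,\qquad|\nabla^j\Rm|\le\Lambda_j,\qquad|\nabla^j\p_t^if|\le\delta\Lambda_{i+j}L^{-2}\qquad(i,j\ge0).
\end{equation}
For a map $y$ to $\R^k$ let $G(y)=(\langle\nabla y^i,\nabla y^j\rangle)$. We call $y:P_r(q)\to\R^k$ a \emph{$\kappa$-splitting map} if
$$\Box y=0,\qquad|y-\xi|\le\kappa r,\qquad|G(y)-I|\le\kappa.$$

\begin{lemma}\label{chart}
Given $\eta\le\eta_0$ and $(\Lambda_j)$, there are $\kappa,\delta>0$ and $r_1$ with the following property. Assume \eqref{H}, and let $y$ be a $2\kappa$-splitting map on $P_r(q)\subset P_L$ with $r\ge r_1$. Then there is a map $z$ to $X$ such that $(y,z)$ is a family of diffeomorphisms from a subset of $P_r(q)$ onto $P_{2r/3}(q)$. It transforms $g$ into a solution of \eqref{dt} with $\|U\|\le\eta$ and $r^2\|F\|\le\eta$ on $Q_{r/2}(q)$.
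\end{lemma}

\begin{proof}
Consider any sequence of such data with $\kappa,\delta\to0$ and $r\to\infty$, with base points in $P_{0.9r}(q)$. Curvature is bounded and unit balls have volume bounded below. So a subsequence converges smoothly, modulo diffeomorphisms independent of time \cite{Ham2}. By \eqref{H}, the maps $(\xi,\zeta)$, after translation, converge uniformly on compact sets to an isometry of every time slice of the limit with $\R^k\times X$. After subtracting constants, $y$ converges smoothly to an ancient solution of the heat equation on $\R^k\times X$ with $G=I$. By the Bochner formula this is an orthonormal linear function of $\xi$.

Embed $X$ in a Euclidean space. Average $\zeta$ with a smooth kernel over $g(t)$-balls of a small radius $\sigma$, and project back to $X$. Call the result $z_0$. Along the sequence, $z_0$ converges smoothly to the same average of the projection $\R^k\times X\to X$. That average tends smoothly to the projection as $\sigma\to0$.

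Thus, for suitable $\sigma,\kappa,\delta,r_1$, the map $(y,z_0)$ is a local diffeomorphism on each time slice of $P_{0.9r}(q)$. The tensor $(y,z_0)^*\bar g-g$ and the velocity $\p_t(y,z_0)$ are as small as we wish in $C^{10}$. Over the ball of radius $0.8r$ this map is proper, has constant orientation, and is properly homotopic to $(\xi,\zeta)$. It has degree one, so it is a diffeomorphism there.

In the coordinates $(y,z_0)$ the metric is $\bar g+\hat u$ and the original time direction is $\p_t+T$, with $\hat u$ and $T$ small in $C^9$. Cut off $\hat u$ and $T$ outside $P_{0.7r}(q)$, so that they are defined on all of $\R^k\times X$ and for all earlier times (a similar device is used in \cite{BK}). We seek $z=\exp_{z_0}\theta$, with $\theta$ tangent to $X$, solving the harmonic map heat flow
$$(\p_t+T)z=\Delta_{\bar g+\hat u,\gamma_0}z.$$
At $\hat u=T=\theta=0$ the linearization in $\theta$ is $\p_t-\Delta_x-\Delta_X$. Since $X$ has no parallel vector fields, its heat kernel decays exponentially in time, and it is an isomorphism between the spaces of bounded $C^{8,\alpha}$ and $C^{6,\alpha}$ sections. The implicit function theorem gives a small solution $\theta$, which is smooth by parabolic regularity.

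On $P_{2r/3}(q)$ the map $(y,z)$ is now a harmonic map heat flow into $(\R^k\times X,\bar g)$. Hence the pushed forward metric solves \eqref{dt}. The bounds on $U$ and $F$ follow from the smallness of $\hat u$ and $\theta$, from \eqref{H}, and from $r\le L$.
\end{proof}

\begin{theorem}\label{gauge}
Given $\eta\le\eta_0$ and $(\Lambda_j)$, let $\kappa$ be as in Lemma \ref{chart}. There is $\delta>0$ such that if \eqref{H} holds and $L\ge1/\delta$, then $P_r$ carries a $\kappa$-splitting map for some $r\in[L/40,L/20]$.
\end{theorem}

\begin{proof}
We enlarge $r_1$ below and then choose $\delta$. We prove by induction over $r=2^ir_1$ that $P_r(q)$ carries a $\kappa$-splitting map whenever $Q_{20r}(q)\subset Q_L$.

Assume this for $r$, and let $Q_{40r}(q)\subset Q_L$. Every $q'\in Q_{8r}(q)$ then has a $\kappa$-splitting map $y_{q'}$ on $P_r(q')$. Lemma \ref{chart} and Theorem \ref{core}(i) apply to it, and to any other $2\kappa$-splitting map $y'$ on $P_r(q')$. In the original coordinates they give, on $P_{r/5}(q')$,
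\begin{equation}\label{mod}
|\nabla^2y'|\le\frac Cr,\qquad|G(y')(q_1,\zeta_1)-G(y')(q_2,\zeta_2)|\le C\,\frac{1+d(q_1,q_2)}r.
\end{equation}
Here we used \eqref{lip}, the bound $|\p_ty'|=|\Delta y'|\le C/r$, and the fact that $G$ is constant for the metrics $\bar g+u_\mu$. Since $\tr\,\p_tg=\tr f-2R$, a covering argument also gives
\begin{equation}\label{pot}
\fint_{P_{8r}(q)}|\tr\,\p_tg|^p\le Cr^{-2p}.
\end{equation}

Solve $\Box y=0$ on $P_{8r}(q)$ with $y=\xi$ on the parabolic boundary, and put $v=y-\xi$. The function $\xi$ is harmonic for $\bar g$, so $|\int v\,\Delta_g\xi\,dV_g|\le C\delta\int|\nabla v|\,dV_g$. Therefore
$$\frac d{dt}\int|v|^2+\int|\nabla v|^2\le C\delta^2r^k+\int|\tr\,\p_tg|\,|v|^2 .$$
The scale invariant Sobolev inequality with exponent $2n/(n-2)$ and averaged integrals holds uniformly on $B_{8r}\times X$. With \eqref{pot} and Gronwall's lemma it gives
\begin{equation}\label{energy}
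\fint_{P_{8r}(q)}\big(r^{-2}|v|^2+|\nabla v|^2\big)\le C\delta^2 .
\end{equation}

By the maximum principle, $y$ oscillates by at most $16r$. For each component of $y$ we have
$$\Box|\nabla y|^2=-2|\nabla^2y|^2-f(\nabla y,\nabla y).$$
Functions of $(y_{q'},t)$ provide cutoff functions $\chi$ with $r|\nabla\chi|+r^2|\Box\chi|\le C$. So the maximum principle for $\chi^2|\nabla y|^2+Cr^{-2}|y-\xi(q)|^2$ gives $|\nabla y|\le C$ on $P_{4r}(q)$.

Consequently, for a small $\theta=\theta(\kappa)>0$ and $q'\in Q_{2r}(q)$, both maps
$$y_\pm=y_{q'}\pm\theta\,(y-\xi(q))$$
are $2\kappa$-splitting on $P_r(q')$. Since
$$2\theta\,\nabla^2y=\nabla^2y_+-\nabla^2y_-,\qquad2\theta^2G(y)=G(y_+)+G(y_-)-2G(y_{q'}),$$
the estimates \eqref{mod} hold for $y$ itself, with a constant $C(\kappa)$.

Now average over $P_{\sigma r}(q')$, where $\sigma<1/5$, and use \eqref{energy} and $G(\xi)=I+O(\delta)$. On the fibre over $q'$ we find
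$$r^{-1}|y-\xi|+|G(y)-I|\le C(\kappa)(\sigma+r^{-1})+C\delta\sigma^{-k-2}.$$
This is at most $\kappa$ if we choose $\sigma$ small, $r_1$ large, and then $\delta$ small. So $y$ is $\kappa$-splitting on $P_{2r}(q)$.

The first step $r=r_1$ is proved with the same Dirichlet problem. There \eqref{pot} and the equicontinuity of $y$ and $G(y)$ follow directly from the bounds \eqref{H}, with constants depending on $r_1$ and $(\Lambda_j)$, and we take $\delta$ small in terms of these.
\end{proof}

\section{Application to collapsing Ricci flows}

In this section $g_\e=dx^2+\e^2\gamma_0$. Parabolic rescaling by $\e^{-1}$ turns it into $\bar g$.

\subsection{Local gradient estimate for the Ricci flow}

We first note that $C^0$-closeness bounds the curvature at the scale of the fibre.

\begin{lemma}\label{curv}
There is $\delta>0$ such that a Ricci flow on $B_L\times X\times(t',t'']$ with $|g-\bar g|\le\delta$ satisfies $|\Rm|\le C\min(\varrho,1)^{-2}$. Here $\varrho$ is the parabolic distance to the parabolic boundary.
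\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\delta\to0$. After shrinking the domains slightly, choose points maximizing $\min(\varrho,1)^2|\Rm|$ and rescale so that $|\Rm|=1$ there. The rescaled flows have bounded curvature on larger and larger parabolic balls and are noncollapsed. By \cite{Shi,Ham2} a subsequence converges smoothly to a non-flat flow. But the rescaled metrics $\bar g$ converge to the Euclidean metric and $\delta\to0$, so the limit is isometric to $\R^n$.
\end{proof}

\begin{theorem}\label{main}
Let $(X,\gamma_0)$ be admissible and $k\ge1$. There are $\delta,c>0$ and constants $C_l$, $C_{j,l}$ with the following property. Let $0<\e\le\delta r$, and let $g(t)$ be a smooth Ricci flow on $B_r\times X\times(-r^2,0]$ with
$$|g(t)-g_\e|_{g_\e}\le\delta.$$
Then on $P_{r/2}$ we have
\begin{equation}\label{ric}
|\Ric|\le\frac{C_0}{r^2},\qquad|\nabla^l\Ric|\le\frac{C_l}{r^2\e^l}.
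\end{equation}
Moreover, for each $q\in Q_{r/2}$ there are time-dependent coordinates $(y,z)\in\R^k\times X$ on $P_{cr}(q)$, with $|\nabla^2y|\le C_0/r$, in which the flow is a Ricci--DeTurck flow $\tilde g$ and
\begin{equation}\label{hor}
|\p_y^j\nabla_z^l(\tilde g-g_\e)|+r^2|\p_y^j\nabla_z^l\p_t\tilde g|+r^2|\p_y^j\nabla_z^l\Ric|\le C_{j,l}\,r^{-j}\qquad(j,l\ge0).
\end{equation}
Here the $2$-tensors are measured with $g_\e$, and the directions of the fibre derivatives $\nabla_z$ are measured with $\gamma_0$.
\end{theorem}

\begin{proof}
Rescale so that $\e=1$. By Lemma \ref{curv} and Shi's local estimates, \eqref{H} holds on $P_{r/3}(q)$ with $f=0$. Choose $\eta\le\eta_0$ so small that Theorem \ref{core}(i) gives $\lambda\le1$. Theorem \ref{gauge} and Lemma \ref{chart} provide the coordinates on a cylinder of radius comparable to $r$. Theorem \ref{core}(i) and then (ii) give all the estimates. Scaling back proves the theorem.
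\end{proof}

\begin{remark}\label{rem}\rm
(a) The constants in Theorems \ref{gauge} and \ref{main} can be chosen uniformly when $\gamma_0$ ranges over a compact family of admissible metrics, because the hypothesis is open in $\gamma_0$ and finitely many models suffice.

(b) The estimate \eqref{ric} holds for every closed Ricci-flat fibre whose universal cover has a parallel spinor. That cover is $\R^m\times X'$ with $X'$ admissible or a point, and we apply the theorem, or the argument of Lemma \ref{curv}, with $k+m$ in place of $k$. In particular the Ricci bound of \cite{HLT} follows from \eqref{ric} and the $C^0$ convergence in \cite{TWY}.

(c) An Einstein metric with $\Ric=\Lambda g$ generates the flow $(1-2\Lambda t)g$. So the theorem applies to collapsing Einstein metrics, including those of holonomy $G_2$ or $Spin(7)$, whenever $|\Lambda|r^2$ is small.
\end{remark}

\subsection{Short time existence for collapsed metrics}

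\begin{theorem}\label{exist}
Let $\mathcal X$ be a compact family of admissible metrics on $X$, and let $k\ge1$ and $\Lambda\ge1$. There are $\delta,\e_0,T,C>0$ with the following property. Let $\e\le\e_0$, and let $(M,g_0)$ be a closed manifold with
$$|\Ric|\le1,\qquad|\Rm|\le\Lambda\e^{-2}.$$
Suppose that every point of $M$ lies on the central fibre of an embedded copy of $B_1\times X$ on which $g_0$ is $\delta$-close in $C^0$ to $dx^2+\e^2\gamma$ for some $\gamma\in\mathcal X$. Then the Ricci flow starting at $g_0$ exists on $[0,T]$, and $|\Ric|\le Ct^{-1/2}$.
\end{theorem}

\begin{proof}
Rescale by $L=1/\e$, so that $|\Rm|\le\Lambda$ and $|\Ric|\le L^{-2}$ initially. The flow exists on an interval $[0,t_1]$, with $t_1=t_1(n,\Lambda)$, on which $|\Rm|\le2\Lambda$. The Ricci tensor solves a linear heat equation with bounded potential. So $|\Ric|\le CL^{-2}$ on $[0,t_1]$, and each of its derivatives is bounded by a constant times $L^{-2}$ on $[t_1/2,t_1]$.

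Let $[0,T_1)$ be the maximal subinterval of $[0,TL^2]$ on which the flow exists and $|g(t)-g_0|\le\delta$. By Lemma \ref{curv} and Shi's estimates, the curvature and its derivatives are bounded on $[t_1/2,T_1)$. In particular the flow extends past $T_1$.

We extend the flow into the past at the cost of a forcing term. Let $\vartheta$ be a smooth nondecreasing function with $\vartheta(t)=t_1/2$ for $t\le0$ and $\vartheta(t)=t$ for $t\ge t_1$. Put $\hat g(t)=g(\vartheta(t))$. Then
$$f=\p_t\hat g+2\Ric(\hat g)=2(1-\vartheta')\Ric(\hat g)$$
vanishes for $t\ge t_1$, and each of its derivatives is $O(L^{-2})$. Put $\ell=\sqrt\delta\,L$. In each of the given charts, $\hat g$ satisfies \eqref{H} on cylinders of radius $\ell$, with $4\delta$ in place of $\delta$ and with constants $\Lambda_j$ independent of $\delta$. We fix $\delta$, and then $\e_0$, so that Theorem \ref{gauge} applies.

Thus, behind any point at a time $t\in[t_1,T_1)$, we have DeTurck coordinates on a cylinder of radius comparable to $\ell$, in which Theorem \ref{core}(i) holds. Let $t_2=4\max(t_1,r_0^2)$. Suppose $t\ge t_2$ and put $\rho=\sqrt t/2$. If $T$ is small, the cylinder of radius $\rho$ based at our point lies in the region of these estimates. On it we have $f=0$ and
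$$\lambda(\rho)\le C\frac\rho\ell+C\Big(\frac\rho\ell\Big)^{2-(k+2)/p}\le C\frac\rho\ell\le1.$$
Theorem \ref{core}(ii) gives
$$|\Ric|\le\frac{C}{\ell\sqrt t}.$$
For $t\le t_2$ the same bound follows from the maximum principle, since the curvature is bounded and $|\Ric|\le L^{-2}$ initially.

Integrating, $|g(t)-g_0|\le C\sqrt t/\ell\le\delta/2$ if $T$ is small. Hence $T_1=TL^2$, and scaling back finishes the proof.
\end{proof}

Let $\pi:M\to B$ be a bundle of closed manifolds with a smooth family $\gamma$ of admissible metrics on its fibres. Given a connection, let $D_i\gamma$ be the Lie derivative of $\gamma$ along the horizontal lift of $\p_i$. Every infinitesimal Ricci-flat deformation on $X$ is uniquely the sum of an element of $\ker\Delta_L$ and a Lie derivative. So there is a unique connection with $D_i\gamma\in\ker\Delta_L$, which we call \emph{canonical}.

For any connection and any metric $h$ on $B$, put $N_i=\frac12\tr D_i\gamma$. O'Neill's formulas \cite[Chapter 9]{Be} for the submersion metric $\pi^*h+\e^2\gamma$ give, up to errors $O(\e^2)$,
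\begin{equation}\label{oneill}
\begin{aligned}
\Ric_{ij}&=\Ric(h)_{ij}-\nabla_{(i}N_{j)}-\tfrac14\langle D_i\gamma,D_j\gamma\rangle,\\
\Ric_{ia}&=\tfrac12(\mathrm{div}\,D_i\gamma-d\,\tr D_i\gamma)_a,\\
\e^{-2}\Ric_{ab}&=-\tfrac12h^{ij}(\nabla_iD_j\gamma-D_i\gamma\,\gamma^{-1}D_j\gamma+N_iD_j\gamma)_{ab}.
\end{aligned}
\end{equation}
Here $i,j$ are horizontal indices and $a,b$ are vertical ones.

\begin{corollary}
For the canonical connection and any $h$, the Ricci flows starting at $\pi^*h+\e^2\gamma$ exist for all small $\e$ on an interval $[0,T]$ independent of $\e$, and satisfy $|\Ric|\le Ct^{-1/2}$.
\end{corollary}

\begin{proof}
The leading mixed term in \eqref{oneill} vanishes, so the Ricci curvature is bounded. Also $|\Rm|\le\Lambda\e^{-2}$. Over small balls of a fixed radius in $B$ the metric is $C^0$-close to a product. So Theorem \ref{exist} applies after a fixed rescaling.
\end{proof}

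\subsection{The limit flow}

Let $\mathcal M=\{\gamma_\nu\}$ be the local moduli space of Ricci-flat metrics on $X$, of arbitrary volume. Its tangent space at $\gamma$ is identified with the kernel of the Lichnerowicz Laplacian of $\gamma$. We give it the metric $\mathcal G(v,v)=\frac14\fint_X|v|^2dV_\gamma$.

\begin{theorem}\label{limit}
Consider a sequence of flows as in Theorem \ref{main}, with $r=1$ and $\e\to0$, in the coordinates given there. After passing to a subsequence, the base components of the metrics converge to a metric $h(y,t)$, and $\e^{-2}$ times the fibre components converge to a map $\phi(y,t)\in\mathcal M$. The convergence is locally uniform, with all derivatives in $y$ and $z$. The pair $(h,\phi)$ is smooth and, modulo diffeomorphisms of the base, solves
$$\p_th=-2\Ric(h)+2\phi^*\mathcal G,\qquad\p_t\phi=\Delta_{h,\mathcal G}\,\phi.$$
\end{theorem}

\begin{proof}
The convergence follows from \eqref{hor}. In the rescaled picture, \eqref{K} gives $u^-=O(\e)$ and Proposition \ref{normal} gives $u^+=u_\mu+O(\e^2)$. These bounds hold in $Y^2$ and persist under derivatives in the unscaled variable $y$. So the limit takes values in $\mathcal M$, and
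$$\tilde g=h_{ij}\,dy^idy^j+\e^2\gamma_{ab}(dz^a+\omega^a_i\,dy^i)(dz^b+\omega^b_j\,dy^j)+\e^2w.$$
Here $h=h(y,t)$ and $\gamma=\gamma(y,t)\in\mathcal M$ are determined by $\mu$. The connection $\omega$ is bounded, and $w$ is bounded with respect to $g_\e$ and has no mixed components.

Up to an error $O(\e)$, the term $\e^2w$ changes \eqref{oneill} by the linearized Ricci operator of the product metric, applied along the fibre. The base part of this change is $-\frac12\Delta_\gamma w_{ij}$, which has mean zero. Its fibre part is a Lichnerowicz Laplacian plus a Lie derivative, and so is orthogonal to $T_\gamma\mathcal M$. It has no mixed part.

We claim that $\omega$ tends to the canonical connection. Since $\Ric$ is bounded, the second line of \eqref{oneill} shows that $\mathrm{div}\,D_i\gamma-d\,\tr D_i\gamma=O(\e)$. The base component of $W$ is
$$W^i=-\Delta_{\tilde g}y^i=W_h^i-N^i+O(\e),\qquad W_h^i=-\Delta_hy^i,$$
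and its fibre component is bounded in $C^1$ with respect to $\gamma_0$, by Proposition \ref{normal}. The tensor $\mathcal L_W\tilde g=\p_t\tilde g+2\Ric$ is bounded by \eqref{hor}, and its mixed part shows that $\nabla_zW^i=O(\e)$. So in any limit at a fixed time, $D_i\gamma$ has constant trace and is divergence-free. Being an infinitesimal Ricci-flat deformation, it lies in $\ker\Delta_L$. This proves the claim, and shows that $N$ is a $1$-form on the base in the limit.

Now pass to the limit in \eqref{dt}, weakly in time. Average the base components over the fibre, and apply the orthogonal projection $\Pi_\gamma$ onto $T_\gamma\mathcal M$ to the fibre components. The terms involving $w$ and the fibre component of $W$ drop out. The terms involving $N$ in \eqref{oneill} cancel against those in $W$. We are left with
\begin{align*}
\p_th&=-2\Ric(h)+\tfrac12\fint_X\langle D_i\gamma,D_j\gamma\rangle\,dy^idy^j+\mathcal L_{W_h}h,\\
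\Pi_\gamma\p_t\gamma&=\Pi_\gamma\,h^{ij}(\nabla_iD_j\gamma-D_i\gamma\,\gamma^{-1}D_j\gamma)+W_h^iD_i\gamma .
\end{align*}
Variations of constant trace preserve the normalized volume form of $\gamma$. Hence the first variation of the energy $\int h^{ij}\mathcal G(D_i\gamma,D_j\gamma)\,dV_h$ shows that the projected term on the right is the tension field $\Delta_{h,\mathcal G}\phi$. This is the asserted system in DeTurck gauge. It is parabolic, so the limit is smooth.
\end{proof}

\subsection{Failure of the gradient estimate for the Ricci tensor}

The factor $\e^{-1}$ in the bound \eqref{ric} for $\nabla\Ric$ cannot be improved.

\begin{theorem}\label{sharp}
There is $c>0$ such that for all small $\e$ the manifold $S^1\times K3$ carries a Ricci flow on $[0,1]$, with fibres of diameter comparable to $\e$, for which
$$|\Ric|\le1\ \text{ on }[0,1],\qquad\sup|\nabla\Ric|(\cdot,1)\ge c/\e .$$
Hence, in every dimension $n\ge5$, a bound on $|\Ric|$ along a closed Ricci flow gives no bound on $|\nabla\Ric|$ in terms of $n$ and the elapsed time.
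\end{theorem}

\begin{proof}
Let $X$ be a Ricci-flat K3 surface, let $\psi\ne0$ be a trace-free element of $\ker\Delta_L$, and put $L=1/\e$. On $(\R/2\pi L\mathbb Z)\times X$ we solve \eqref{dt} with $u=0$ for $t\le-L^2$ and
$$f=aL^{-2}\chi(t/L^2)\cos(x/L)\,\psi.$$
Here $\chi\ge0$ is a nonzero bump function supported in $(-1,0)$, and $a>0$ is a small constant independent of $L$. The solution of $(\p_t-\p_x^2)\mu_0=f$ which vanishes at early times equals $c_0a\,e^{-t/L^2}\cos(x/L)\psi$ for $t\ge0$, with $c_0>0$.

Put $\eta=A_0a$ with $A_0$ large, and suppose that $\|U\|\le\eta$ up to some time not exceeding $2L^2$. By Theorem \ref{core}(i) and Proposition \ref{normal}, the averaged $L^p$ norm of $\Pi\Q(u)$ is at most $C\eta^2L^{-2}$. So \eqref{mu} gives $|\mu-\mu_0|\le C\eta^2$. Lemma \ref{lin}, applied to $u$, then gives $\|U\|\le C(a+\eta^2)\le\eta/2$, if $A_0$ is large and $a$ is small. By continuity the solution exists up to time $2L^2$, with $\|U\|\le\eta$.

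For $t\ge0$ it is a Ricci--DeTurck flow, and Theorem \ref{core}(ii) applies on $[L^2/2,2L^2]$ with $\lambda\le Ca$. In particular $|\Ric|\le CaL^{-2}$ there. Also $|\p^j\Pi\Q|\le Ca^2L^{-2-j}$ for $j=0,1$. Interior estimates for \eqref{mu} therefore give $|\p^2(\mu-\mu_0)|\le Ca^2L^{-2}$ at time $2L^2$.

The expression $E=\int_X\langle\Ric+\frac12\p_x^2u,\psi\rangle$ is even. It satisfies $dE(0)=0$, since $\psi$ is orthogonal to the image of $\Delta_L$ and to Lie derivatives. So $|E|\le Ca^2L^{-2}$ by Proposition \ref{normal}. For small $a$ we conclude that
$$\Big|\int_X\langle\Ric,\psi\rangle\Big|\ge c_1aL^{-2}\qquad\text{at }x=0,\ t=2L^2 .$$

The only parallel symmetric tensors on $X$ are the multiples of $\gamma_0$. Hence $\psi=\nabla^*\nabla\psi'$ for some $\psi'$. Integration by parts bounds the last integral by
$$C\sup|\bar\nabla\Ric|\le C\sup|\nabla\Ric|+Ca^2L^{-2}.$$
Thus $\sup|\nabla\Ric|\ge c_2aL^{-2}$ at time $2L^2$, if $a$ is small. Restrict to $[L^2,2L^2]$, remove the DeTurck diffeomorphisms and rescale by $\e$. This gives the required flow. For $n>5$, take its product with a flat torus.
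\end{proof}

\begin{thebibliography}{99}
\bibitem{AKWW} B. Ammann, K. Kr\"oncke, H. Weiss and F. Witt, Holonomy rigidity for Ricci-flat metrics, Math. Z. 291 (2019).
\bibitem{BK} R. H. Bamler and B. Kleiner, Uniqueness and stability of Ricci flow through singularities, Acta Math. 228 (2022).
\bibitem{Be} A. L. Besse, Einstein Manifolds, Springer, 1987.
\bibitem{CC} J. Cheeger and T. H. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann. of Math. 144 (1996).
\bibitem{Chen} C.-W. Chen, Shi-type estimates of the Ricci flow based on Ricci curvature, arXiv:1602.01939.
\bibitem{CCM} X. Chen, L. J. Cheng and J. Mao, A probabilistic method for gradient estimates of some geometric flows, arXiv preprint, 2013.
\bibitem{DWW} X. Dai, X. Wang and G. Wei, On the stability of Riemannian manifold with parallel spinors, Invent. Math. 161 (2005).
\bibitem{DWY} X. Dai, G. Wei and R. Ye, Smoothing Riemannian metrics with Ricci curvature bounds, Manuscripta Math. 90 (1996).
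\bibitem{Ham} R. S. Hamilton, Three-manifolds with positive Ricci curvature, J. Differential Geom. 17 (1982).
\bibitem{Ham2} R. S. Hamilton, A compactness property for solutions of the Ricci flow, Amer. J. Math. 117 (1995).
\bibitem{HLT} H.-J. Hein, M.-C. Lee and V. Tosatti, Collapsing immortal K\"ahler--Ricci flows, arXiv:2405.04208.
\bibitem{HT1} H.-J. Hein and V. Tosatti, Higher-order estimates for collapsing Calabi--Yau metrics, arXiv:1803.06697.
\bibitem{HT2} H.-J. Hein and V. Tosatti, Smooth asymptotics for collapsing Calabi--Yau metrics, arXiv:2102.03978.
\bibitem{Lie} G. M. Lieberman, Second Order Parabolic Differential Equations, World Scientific, 1996.
\bibitem{Lott} J. Lott, Dimensional reduction and the long-time behavior of Ricci flow, Comment. Math. Helv. 85 (2010).
\bibitem{MS} V. Maz'ya and T. Shaposhnikova, On pointwise interpolation inequalities for derivatives, Math. Bohem. 124 (1999).
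\bibitem{Mu} R. M\"uller, Ricci flow coupled with harmonic map flow, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem{Ses} N. Sesum, Linear and dynamical stability of Ricci-flat metrics, Duke Math. J. 133 (2006).
\bibitem{Shi} W. X. Shi, Deforming the metric on complete Riemannian manifolds, J. Differential Geom. 30 (1989).
\bibitem{Sim} M. Simon, Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature, Comm. Anal. Geom. 10 (2002).
\bibitem{TWY} V. Tosatti, B. Weinkove and X. Yang, The K\"ahler--Ricci flow, Ricci-flat metrics and collapsing limits, Amer. J. Math. 140 (2018).
\end{thebibliography}

\end{document}
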